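\documentclass[reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\p}{\partial}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bD}{\mathbb D}
\newcommand{\Lb}{\underline L}
\newcommand{\mm}{\mathbf m}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ee}{\mathbf e}
\newcommand{\Scri}{\mathcal I^+}
\newcommand{\nn}[1]{[\![#1]\!]}
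\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dv}{div}

\title[Price's law for Dirac fields on dynamical black holes]{Price's law for massless Dirac fields on dynamical black hole backgrounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the late-time behaviour of massless Dirac fields on black hole spacetimes without symmetry that converge, at an arbitrarily slow polynomial rate, to a subextremal Kerr--Newman metric. No decay of the field is assumed. Up to an order fixed by the regularity at null infinity, the possible decay rates are exactly $\tau^{-3},\tau^{-4},\dots$, and each has an explicit profile valid from the horizon to null infinity. For metrics with Bondi--Sachs asymptotics we obtain Price's law: the $\tau^{-3}$ tail is given by the Newman--Penrose constants, and compactly supported data have a $\tau^{-4}$ tail. The latter contains a term that is absent on Schwarzschild.
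\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the massless Dirac equation
\begin{equation}\label{weyl}
\nabla^{AA'}\Phi_A=0
\end{equation}
on a black hole that is still settling down. On Schwarzschild, Ma and Zhang \cite{MZ} computed the leading term of the solution in the whole exterior region. It has order $\tau^{-3}$ if the first Newman--Penrose constant is nonzero, and in general order $\tau^{-4}$ otherwise. Millet \cite{Mi} obtained the $\tau^{-4}$ term on subextremal Kerr. Both arguments use stationarity and the Teukolsky equation. We prove these laws for metrics that have no symmetry at all.

We first describe the final state. Let $M>0$, $a^2+e^2<M^2$ and $\Delta=r^2-2Mr+a^2+e^2$. Let $r_+$ be the larger root of $\Delta$, and fix $r_0\in(M,r_+)$. In ingoing Kerr--Newman coordinates $(v_*,r,\theta,\phi)$ put
\[
\tau=v_*-2r-4M\log(r/M),\qquad v=\tau+2r,\qquad x=1/r,\qquad \mu=x^2\Delta .
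\]
Null infinity $\Scri$ is $\{x=0\}$. In the coordinates $(\tau,x,\theta,\phi)$, the metric $\tilde g_0=(r^2+a^2\cos^2\theta)^{-1}g_{KN}$ has inverse $-\Lb_0L_0+\mm_0\bar\mm_0$, where
\begin{gather*}
\Lb_0=(2+4Mx)\p_\tau+x^2\p_x,\qquad L_0=-\mu\p_x+b_0\p_\tau+2a\p_\phi,\\
\mm_0=\p_\theta+i\csc\theta\,\p_\phi+ia\sin\theta\,\p_\tau,\qquad b_0=8M^2-2e^2-4M(a^2+e^2)x .
\end{gather*}
On this background \eqref{weyl} is the system
\begin{equation}\label{KN}
\Lb_0\psi_+=(\eth+ia\sin\theta\,\p_\tau)\psi_-,\qquad (L_0+r-M)\psi_-=(\eth'-ia\sin\theta\,\p_\tau)\psi_+
\end{equation}
for scalars $\psi_\pm$ of spin weight $\pm\frac12$; see \cite{Te,Ch,Pa} and \cite[Appendix A]{MZ}. Here $\eth$ and $\eth'=-\eth^*$ are the edth operators of the unit sphere. As in \cite{MZ}, the orthonormal harmonics $Y^\pm_{\ell m}$ are labelled by $\ell=1,2,\dots$ and half-integers $|m|\le\ell-\frac12$, with $\eth Y^-_{\ell m}=-\ell Y^+_{\ell m}$ and $\eth'Y^+_{\ell m}=\ell Y^-_{\ell m}$. The projection onto the $\ell$ mode is $\Pi_\ell$.

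To describe the dynamical metrics, put
\[
\lambda=x+\tau^{-1},\qquad s=x/\lambda=\tau/(\tau+r),\qquad t=\tau+\lambda^{-1}\in(\tau,2\tau].
\]
We work on $\mathcal M=\{t\ge t_0,\ r\ge r_0\}$, with $t_0$ large depending on the metric. Let $Z$ stand for any of $\tau\p_\tau$, $x\p_x$ and the rotations $\Omega_1,\Omega_2,\Omega_3$. For $\gamma\notin\mathbb Z$, let $\cA^p_\gamma$ be the space of smooth (spin-weighted) functions on $\mathcal M$ with
\[
|(\lambda\p_x)^jZ^kf|\lesssim_{j,k}\tau^{-p}(1+s^{\gamma-j})\qquad\text{for all }j,k\ge0 .
\]
Thus $p$ is a decay rate and $\gamma$ is the H\"older regularity at $\Scri$.

\begin{definition}\label{def:adm}
Let $\gamma>0$, $\gamma\notin\mathbb Z$. A metric $g$ on $\mathcal M$ is \emph{admissible of order $\gamma$} if it is conformal to a metric $\tilde g$ with the following properties, for some $\delta>0$.
\begin{enumerate}
\item $\tilde g^{-1}-\tilde g_0^{-1}$ is a quadratic form in $\mathbb E=\{\lambda^{-1}\p_\tau,\lambda\p_x,\Omega_i\}$ with coefficients in $\cA^\delta_{\gamma+1}$.
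\item $\Scri$ is null, that is, $\tilde g^{-1}(dx,dx)=0$ at $x=0$.
\end{enumerate}
\end{definition}

In $\{r\le\tau\}$ this says that, up to a conformal factor, the Cartesian components of $g-g_{KN}$ and their $Z$-derivatives are $O(\tau^{-\delta})$. At $\Scri$ it asks for $C^{1+\gamma}$ regularity only. The Einstein equations are not imposed.

Section \ref{sec:eq} extends the definition of $\psi_\pm$ to admissible metrics. We use the rescalings
\begin{equation}\label{rescale}
\Psi_\pm=r\psi_\pm,\qquad u=(\lambda^2\Psi_+,\lambda\Psi_-),
\end{equation}
and the spaces $\cX^p=\{u:u_+\in\cA^p_\gamma,\ u_-\in\cA^p_{\gamma+1}\}$. In particular, $u\in\cX^p$ implies
\[
|\p_\tau^j(r^{-1}\psi_+)|\lesssim v^{-2}\tau^{2-p-j},\qquad |\p_\tau^j\psi_-|\lesssim v^{-1}\tau^{1-p-j}
\]
for all $j$, uniformly in $r\ge r_0$.

A smooth solution on $\{t\ge t_1\}\subset\mathcal M$ is called \emph{regular} if $u$ obeys the bounds defining $\cX^0$ on some bounded slab $\{t_1\le t\le t_2\}$. This holds if the data are \emph{compactly supported}, meaning that they are smooth on $\{t=t_0\}$ and vanish near $\Scri$. It also holds if $\Psi$ is smooth up to $\Scri$. We write $\beta_0=\Psi_-|_{x=0}$ and $\alpha_j=\frac1{j!}\p_x^j\Psi_+|_{x=0}$ for $j<\gamma$.

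For $n\ge0$ and $1\le\ell\le n+1$, let $u^n_{\ell m}\in\cX^{n+3}$ be the field with components
\begin{equation}\label{profile}
\begin{aligned}
\psi_+&=R_{\ell m}(r)\,\p_\tau^{n+1-\ell}(\tau^{-\ell}v^{-\ell-1})\,Y^+_{\ell m},\\
\psi_-&=r^{\ell-1}\,\p_\tau^{n+1-\ell}(\tau^{-\ell-1}v^{-\ell})\,Y^-_{\ell m},
\end{aligned}
\qquad
R_{\ell m}=\begin{cases}r-M+2iam,&\ell=1,\\ r^\ell,&\ell\ge2.\end{cases}
\end{equation}

\begin{thm}[Classification of tails]\label{thm:main}
Let $g$ be admissible of order $\gamma$. For every regular solution of \eqref{weyl}, exactly one of the following holds.
\begin{enumerate}
\item[(a)] $u\in\cX^p$ for every $p<\gamma+2$.
\item[(b)] There are an integer $0\le n<\gamma-1$, constants $c_{\ell m}$ not all zero, and $\epsilon>0$ such that
\begin{equation}\label{expansion}
u-\sum_{\ell\le n+1}\sum_m c_{\ell m}u^n_{\ell m}\in\cX^{n+3+\epsilon}.
\end{equation}
\end{enumerate}
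The constants in \eqref{expansion} are determined by
\begin{equation}\label{limit}
\lim_{\tau\to\infty}\alpha_{n+1}=\sum_{\ell,m}\frac{(n+1-\ell)!}{2^{n+\ell+2}}\binom{-\ell-1}{n+1}c_{\ell m}Y^+_{\ell m}.
\end{equation}
Every $n$ and every $(c_{\ell m})$ allowed in (b) occurs for some regular solution.
\end{thm}

If the hypotheses hold for all $\gamma$, a solution therefore either has one of the tails \eqref{expansion} or decays faster than every power of $\tau$.

To read off $n$ from the data we need the usual asymptotics of an isolated system. An admissible metric of order $\gamma>1$ is \emph{of Bondi type} if, in $\{x\tau\le2\}$,
\begin{equation}\label{bondi}
\tilde g=2\,d\tau\,dx-x^2F\,d\tau^2+h_{AB}(d\theta^A-U^Ad\tau)(d\theta^B-U^Bd\tau),\qquad \det h=\det\mathring h,
\end{equation}
where $\mathring h$ is the round metric, and if, as $x\to0$,
\begin{equation}\label{bondi2}
F=1+o(1),\qquad h=\mathring h+xC+o(x),\qquad U^A=-\tfrac12x^2\mathring\nabla_BC^{AB}+o(x^2).
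\end{equation}
These are the Bondi--Sachs asymptotics \cite{Sa}, with the Bondi factor $e^{2\beta}$ absorbed into $x$. The shear $C(\tau,\theta,\phi)$ carries the gravitational radiation. If $\gamma>2$, we define the mass aspect $\fm$ by $F=1-2\fm x+o(x)$. For metrics of the form \eqref{bondi}, components near $\Scri$ are taken in the tetrad of Section \ref{sec:NP}.

\begin{thm}[Price's law]\label{thm:price}
Let $g$ be of Bondi type and consider a regular solution.
\begin{enumerate}
\item[(i)] The Newman--Penrose quantity $\Pi_1\alpha_1$ is independent of $\tau$, and \eqref{expansion} holds with $n=0$ and $\sum_mc_{1m}Y^+_{1m}=-4\Pi_1\alpha_1$.
\item[(ii)] Let $\gamma>2$ and $\Pi_1\alpha_1=0$; the latter holds for compactly supported data. Then \eqref{expansion} holds with $n=1$. With $\Pi=\Pi_1+\Pi_2$ and any cut $\{\tau=\tau_1\}$ of $\Scri$,
\begin{equation}\label{coeff}
\sum_{\ell,m}c_{\ell m}Y^+_{\ell m}=\frac{16}3\Pi\alpha_2(\tau_1)+\frac83\int_{\tau_1}^\infty\Pi\big(3\fm\alpha_0+\cB_1\alpha_0+\cB_2\beta_0\big)\,d\tau .
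\end{equation}
The angular operators $\cB_1,\cB_2$ are given in \eqref{B12}. They vanish if $h=\mathring h$ and $U=0$.
\item[(iii)] Let $\gamma>2$. Suppose that in $\{x\tau\le2\}$ the tensor $\tilde g^{-1}$ differs from its Schwarzschild value ($F=1-2Mx$, $h=\mathring h$, $U=0$) by a quadratic form in $\mathbb E$ with coefficients in $\cA^{1+\delta}_{\gamma+1}$. Then every $(c_{1m})\in\mathbb C^2$ in (ii) is attained by compactly supported data.
\end{enumerate}
\end{thm}

In case (ii) we have, uniformly for bounded $r$ and hence also on the horizon,
\[
\tau^4\psi_+\to-3\sum_mc_{1m}(r-M+2iam)Y^+_{1m},\qquad \tau^4\psi_-\to-3\sum_mc_{1m}Y^-_{1m}.
\]
Under (iii) these limits are nonzero for all compactly supported data outside a subspace of complex codimension two. The hypothesis of (iii) says that near $\Scri$ the dynamical part of the metric is eventually smaller than the term $M/\tau$.

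The last theorem exhibits two effects of the time dependence.

\begin{thm}\label{thm:dyn}
Let $g$ be admissible of order $\gamma>2$ and of the form \eqref{bondi} with $h=\mathring h$ and $U=0$. Let $\chi(\tau)\not\equiv0$ be real, smooth and compactly supported in $(t_0/2,\infty)$.
\begin{enumerate}
\item[(i)] If $F=1-2(M+\chi)x$, then every $(c_{2m})\in\mathbb C^4$ in Theorem \ref{thm:price}(ii) is attained by compactly supported data.
\item[(ii)] If $F=1+\chi-2Mx$, then every tail \eqref{expansion} with $n=0$ is attained by compactly supported data.
\end{enumerate}
\end{thm}

Such metrics are obtained by interpolating with $\tilde g_0$ in $\{2\le x\tau\le3\}$. The term $u^1_{2m}$ is as large as $u^1_{1m}$ where $r\gtrsim\tau$. So by (i), an arbitrarily small variation of the mass changes the shape of the leading term found in \cite{MZ}. By (ii), condition \eqref{bondi2} cannot be dropped from Theorem \ref{thm:price}.

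\begin{remark}
On Schwarzschild, $u^0_{1m}$ and $u^1_{1m}$ are the profiles of the two main theorems of \cite{MZ}, and $\gamma>1$, $\gamma>2$ play the role of the decay assumptions made there on the data. The coefficient $c_{-\mathfrak s,j}$ stated in the arXiv version of \cite{MZ} has an additional term, proportional to $(\tau/v)^j-(\tau/v)^{j+2}$. It appears to be a slip in a final simplification, since the unsimplified expression in \cite[Section 6.2]{MZ} agrees with \eqref{profile}.

Unlike \cite{MZ}, we assume bounds on all $Z$-derivatives and do not count them. We also take the metric as given: we do not verify Definition \ref{def:adm} for the spacetimes produced by nonlinear stability theorems.
\end{remark}

\subsection{Outline of the proof}

The Dirac charge is conserved and positive on every spacetime. Together with the red-shift, this bounds the growth of all unweighted derivatives by one fixed power of $\tau$, without any analysis of trapping. By interpolation, a loss of derivatives then costs only $\tau^\epsilon$.

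A weak local energy estimate on \emph{exact} Kerr--Newman, with arbitrary polynomial losses, is therefore enough. We use it to show that all derivatives $Z^ku$ obey a common polynomial bound.

This bound is improved in small steps. For large $r$ we compare with the flat equation and apply a conformal inversion, which sends timelike infinity to a point. The tails are the Taylor polynomials at that point. For $r\ll\tau$ we invert the stationary operator. Finally, we compute the first two tails from the equations on $\Scri$.

\subsection{Related works}

The decay rates go back to Price \cite{Pr}. Leading terms on stationary black holes were obtained in \cite{AAG,H1} for scalar waves and in \cite{MZ,MZ2,Mi} for fields with spin. On nonstationary spacetimes, Metcalfe, Tataru and Tohaneanu \cite{MTT,MTT2} derived upper bounds for scalar and Maxwell fields from local energy decay. Our alternation between a far and a near region follows them.

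The closest work is that of Luk and Oh \cite{LO}. For scalar wave equations and systems of wave equations on dynamical spacetimes, they show that a solution satisfying weak decay bounds has a tail determined by the limits of its higher radiation fields. They also observed that time dependence changes the tails of higher modes; see also \cite{GK}. Formula \eqref{limit} and Theorem \ref{thm:dyn} are Dirac counterparts of these ideas. In our setting the weak bounds are proved rather than assumed. Hintz \cite{H2} obtains regularity with respect to weighted vector fields for wave-type equations on asymptotically Kerr spacetimes by microlocal methods. Tresoldi \cite{Tr} proved stability of Schwarzschild for the spherically symmetric Einstein--Dirac system, with rates that are not expected to be sharp.

We borrow red-shift commutation from \cite{DR}, frequency-dependent multipliers from \cite{DRS}, the recovery of derivatives from scaling and rotations from \cite{KS}, and conformal mapping as a tool for decay from \cite{Chr}. The constants of Newman and Penrose, and their interpretation as the value of the field at timelike infinity, are from \cite{NP68}.

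\subsection*{Overview of the paper}
Section \ref{sec:prelim} sets up the equation. Sections \ref{sec:energy} and \ref{sec:iled} contain the energy and local energy estimates, and Section \ref{sec:vf} the weighted bounds. Theorem \ref{thm:main} is proved in Section \ref{sec:asymp}, and Theorems \ref{thm:price} and \ref{thm:dyn} in Section \ref{sec:price}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions}
We may assume $\delta<\frac12$. The constant $R$ is a large fixed radius. The cutoff $\zeta$ is smooth, equals $1$ on $(-\infty,1]$ and vanishes on $[2,\infty)$. The area element of the unit sphere is $d\omega$. We write $|Z^{\le k}w|$ for the sum over all products of at most $k$ fields, and $w=O_Z(A)$ if $|Z^kw|\lesssim_kA$ for all $k$. Put
\[
S=\tau\p_\tau-x\p_x,\qquad \Gamma\in\{S,\Omega_i\},\qquad \bD\in\{\p_\tau,\lambda x\p_x,\lambda\Omega_i\},\qquad |Dw|=|\bD w|+\lambda|w| .
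\]
Where $r\lesssim\tau$, the fields $\bD$ are equivalent to Cartesian derivatives. Where $r\gtrsim\tau$, they are equivalent to $\tau^{-1}Z$. Everywhere $|Z^{\le1}w|\lesssim\tau|Dw|$.

By the Leibniz rule, $\cA^0_\gamma\cA^p_\beta\subset\cA^p_\beta$ for $\beta\le\gamma$. By Taylor's formula, the elements of $\cA^p_{\gamma+1}$ that vanish on $\Scri$ form the space $s\cA^p_\gamma$.

\subsection{The equation}\label{sec:eq}

A tetrad with $\tilde g^{-1}=-\Lb L+\mm\bar\mm$ is \emph{adapted} if $\Lb x=\mm x=0$ on $\Scri$ and if $\lambda^{-1}(\Lb-\Lb_0)$, $\lambda(L-L_0)$ and $\mm-\mm_0$ are combinations of $\mathbb E$ with coefficients in $\cA^\delta_{\gamma+1}$. As usual, $\mm$ has spin weight one.

Adapted tetrads exist. The frame $(\lambda^{-1}\Lb_0,\lambda L_0,\mm_0,\bar\mm_0)$ is uniformly equivalent to $\mathbb E$. Applying to it the square root of $\tilde g^{-1}\tilde g_0$, which is close to the identity, gives a tetrad for $\tilde g$ with the required bounds. Then perform the null rotation $\mm\mapsto\mm-\zeta(x\tau)(\mm x/Lx)L$. It gives $\mm x=0$ on $\Scri$, and $\Lb x=0$ follows because $\Scri$ is null.

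Equation \eqref{weyl} is conformally invariant, so we may write it for $\tilde g$, in the dyad of an adapted tetrad. We obtain $\Psi$ by multiplying both components by $J^{1/2}e^{i\vartheta}$. Here $J\,d\tau\,dx\,d\omega$ is the volume form of $\tilde g$, and $\vartheta$ is real with $\vartheta-\frac12\arg(r-ia\cos\theta)\in\cA^\delta_{\gamma+1}$. The equation becomes $P\Psi=0$, where
\[
P=\begin{pmatrix}\Lb&-\mm\\-\bar\mm&L\end{pmatrix}+\text{terms of order zero}.
\]
Conservation of the Dirac current says that $P$ is formally skew-adjoint for $d\tau\,dx\,d\omega$. The phase $\vartheta$ is the one used in \eqref{KN}. Thus on Kerr--Newman and on Minkowski space the operators are
\[
P_0=\begin{pmatrix}\Lb_0+x&-\eth-ia\sin\theta\,\p_\tau\\-\eth'+ia\sin\theta\,\p_\tau&L_0-\frac12\p_x\mu\end{pmatrix},\qquad
P_\flat=\begin{pmatrix}2\p_\tau+x^2\p_x+x&-\eth\\-\eth'&-\p_x\end{pmatrix}.
\]
In terms of \eqref{rescale}, put $\cP u=(\lambda^2(P\Psi)_+,\lambda^3(P\Psi)_-)$, and define $\cP_0$ and $\cP_\flat$ in the same way. These operators are formally skew-adjoint for $\lambda^{-4}d\tau\,dx\,d\omega$.

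Let $\cV$ be the space of operators
\begin{equation}\label{V}
c_0\p_\tau+\lambda\Big(c_1x\p_x+\sum_ic_{2,i}\Omega_i+c_3\Big)+c_4\diag(0,1)\lambda^2\p_x
\end{equation}
with matrices $c_0,\dots,c_3$ and a scalar $c_4$ in $\cA^0_\gamma$. They map $\cX^p$ to $\cY^p:=\lambda\cA^p_\gamma$, and $[Z,\cV]\subset\cV$.

\begin{lemma}\label{lem:structure}
We have $\cP_\flat\in\cV$, $\cP_0-\cP_\flat\in\lambda\cV$ and $\cP-\cP_0\in\tau^{-\delta}\cV$.
\end{lemma}

\begin{proof}
The first two claims are read off from the matrices. For the third, note that $\cP=\lambda^{5/2}\tilde P\lambda^{-3/2}$, where $\tilde P$ is the operator for the boosted tetrad $(\lambda^{-1}\Lb,\lambda L,\mm)$. The terms of order zero in $\tilde P$ are linear in the commutator coefficients and divergences of this frame and in the frame derivatives of $\vartheta$. The commutator coefficients and divergences of $\mathbb E$ lie in $\cA^0_{\gamma+1}$. Hence the terms of order zero differ from their Kerr--Newman values by elements of $\cA^\delta_\gamma$. Outside the lower right entry, the coefficient of $\lambda\p_x$ in $\tilde P-\tilde P_0$ vanishes on $\Scri$. It therefore lies in $s\cA^\delta_\gamma$, and $s\lambda\p_x=x\p_x$.
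\end{proof}

\subsection{The charge inequality and commutators}

The principal symbol of $\cP$ at $dt$ is uniformly positive definite. Indeed, for $\cP_\flat$ it is diagonal with entries at least $1$, which settles the region $r\ge R$. For $r\le R$ and $\tau\to\infty$ we have $\Lb t\to1+4Mx$, $Lt\to b_0+\Delta>M^2$ and $|\mm t|\to|a|\sin\theta$.

The boundary $\{r=r_0\}$ is spacelike, and charge flows out through it, since $\Delta(r_0)<0$. By \eqref{V} and $Lx<0$, the same holds for the hypersurfaces $\{x=\varepsilon e^{Ct}\}$ near $\Scri$ if $C$ is large. Let $\|w(t)\|$ be the norm in $L^2(\lambda^{-4}dx\,d\omega)$ on a level set of $t$. Integrating the current over $\{x\ge\varepsilon e^{Ct}\}$ and letting $\varepsilon\to0$ gives, for every smooth $w$,
\begin{equation}\label{charge}
\|w(t_2)\|\lesssim\|w(t_1)\|+\int_{t_1}^{t_2}\|\cP w(t)\|\,dt .
\end{equation}
Put $\nn w_\nu^2=\int_{t_1}^{t_2}t^{-2\nu-1}\|w(t)\|^2dt$. Hardy's inequality gives, uniformly in $t_1$ and $t_2$,
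\begin{equation}\label{charge2}
\nn w_\nu\lesssim_\nu\|w(t_1)\|+\nn{\tau\cP w}_\nu\qquad(\nu>0).
\end{equation}

A \emph{source} is an $f\in\cY^2$ whose extension by zero to $t<t_0$ is smooth. We denote by $\cG f$ the solution of $\cP u=f$ with zero data on $\{t=t_0\}$. It is smooth on $\mathcal M$, by the theory of symmetric hyperbolic systems. Note that $\|\tau Z^kf(t)\|\lesssim_k1$.

Let $T$ be the operator on $u$ that corresponds to $\p_\tau$ acting on $\Psi$. Then $\cP_0T=T'\cP_0$, where $T$ and $T'$ differ from $\p_\tau$ by diagonal matrices in $\cA^1_{\gamma+1}$. Also $\cP_\flat S=(S+1)\cP_\flat$ and $[\cP_\flat,\Omega_i]=0$.

\begin{lemma}\label{lem:comm}
Let $u=\cG f$. For every $k$, $\|Z^ku(t)\|$ is locally bounded in $t$, and
\begin{align}
|\cP T^ku|&\lesssim|Z^{\le k}f|+\tau^{-1-\delta}|DT^{\le k-1}u|,\label{commT}\\
|\cP\Gamma^ku|&\lesssim|Z^{\le k}f|+(\lambda+\tau^{-\delta})|D\Gamma^{\le k-1}u|.\label{commG}
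\end{align}
Moreover, every smooth $w$ satisfies
\begin{equation}\label{KS}
|Z^{\le k}w|\lesssim|\Gamma^{\le k}w|+\lambda^{-1}|Z^{\le k-1}\cP w|\qquad\text{in }\{r\ge R\}.
\end{equation}
\end{lemma}

\begin{proof}
In $\{x\tau\le2\}$ the coefficient $c_4$ of $\cP$ can be taken close to $-1$. In $\{x\tau\ge1\}$ the last term of \eqref{V} can be included in $c_1$. So every $V\in\cV$ is an $\cA^0_\gamma$-multiple of $\cP$ plus an operator with $c_4=0$. In particular $|Vw|\lesssim|Dw|+|\cP w|$.

Together with Lemma \ref{lem:structure} and induction on $k$, this gives \eqref{commT}, \eqref{commG} and $|\cP Z^ku|\lesssim|Z^{\le k}f|+|Z^{\le k}u|$. Gr\"onwall's inequality on the regions $\{x\ge\varepsilon e^{Ct}\}$ then gives local boundedness.

For \eqref{KS}, substitute $\tau\p_\tau=S+x\p_x$ and put $\xi=(x\p_xw_+,\lambda\p_xw_-)$. Then
\[
\lambda^{-1}\cP w=\big(\diag(2-s,-1)+O(\lambda+\tau^{-\delta})\big)\xi+O(1)\Gamma^{\le1}w,
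\]
with all coefficients in $\cA^0_\gamma$. For $r\ge R$ we can solve for $\xi$. So each $Zw$ is an $\cA^0_\gamma$-combination of $\Gamma^{\le1}w$ and $\lambda^{-1}\cP w$. Differentiating this identity gives \eqref{KS} by induction.
\end{proof}

\subsection{The stationary operator}
Put $\mathring w=\diag(s^2,s)w$, so that $\mathring u=(r^{-1}\psi_+,\psi_-)$. Where $r\lesssim\tau$, this change of unknown and its inverse are $O_Z(1)$. We have $\diag(s^2,s^3)\cP_0w=\cL\mathring w$, where $\cL=A\p_\tau+H$ is stationary, $A=O_Z(1)$, and
\begin{equation}\label{H}
H=\diag(r^{-1},r^{-2})\,H'\diag(r,1),\qquad H'=\begin{pmatrix}-\p_r&-\eth\\-\eth'&\Delta\p_r+r-M+2a\p_\phi\end{pmatrix}.
\end{equation}
The spaces $L^2$ and $H^k$ refer to the measure $r^2dr\,d\omega$ and the derivatives $\p_r$, $r^{-1}\Omega_i$. On spacetime we add $d\tau$ and $\p_\tau$.

\section{Energy estimates}\label{sec:energy}

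In this section $t_2\ge t_1+1$. The symbol $C_1$ denotes constants that may depend on $t_1$ and on the solution, but not on $t_2$. Implicit constants depend on neither $t_1$ nor $t_2$.

\begin{lemma}[Red-shift estimate]\label{lem:red}
Let $k\ge2$. If $t_1$ is large, depending on $k$, then every smooth $w$ satisfies
\begin{equation}\label{red}
\nn{1_{r\le\tau}\bD^{\le k}w}_1\lesssim C_1+\nn{T^{\le k}w}_1+\nn{\bD^{\le k}\cP w}_1 .
\end{equation}
For smooth $w$ independent of time,
\begin{equation}\label{red0}
\|w\|_{H^k(r\le R)}\lesssim\|Hw\|_{H^k(r\le R+2)}+\|w\|_{L^2(r\le R+2)}.
\end{equation}
\end{lemma}

\begin{proof}
Use the coordinates $(t,r,\theta,\phi)$, in which $|\p_t^{\le k}w|\sim|T^{\le k}w|$. In $\{R-2\le r\le2\tau\}$ the field $\p_t$ is uniformly timelike, so the spatial part of $\cP$ is uniformly elliptic. Interior elliptic estimates on unit balls in each slice then bound $\bD^{\le k}w$ in $\{R-1\le r\le\tau\}$ by the right side of \eqref{red}.

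For $r\le R+1$ let $\psi$ be the field related to $w$ by \eqref{rescale}. The operator acting on $\psi$ is
\[
Q=r^{-1}Pr=A'(r,\theta)\p_t+H'+O(t^{-\delta})\p^{\le1},
\]
and it is formally skew-adjoint for $d\tau\,dr\,d\omega$. Let $X=\nn{1_{r\le R}\p^{\le k}\psi}_1$, and let $X'$ be the right side of \eqref{red} plus $t_1^{-\delta}X$. Call a quantity \emph{small} if, for every $\varepsilon>0$, its norm on $\{r\le R\}$ is at most $\varepsilon X+C_\varepsilon X'$. It suffices to show that $\p^{\le k}\psi$ is small.

By the interpolation inequalities on an interval, applied in each variable and on each harmonic, all derivatives of order less than $k$ are small. So are all derivatives of order $k$ that contain a $\p_t$.

Now commute with $\p_r^k$. The function $\varphi=\zeta(r-R+1)\p_r^k\psi$ satisfies
\[
\big|\big(Q+k\Delta'\diag(0,1)\big)\varphi\big|\lesssim|\p^{\le k}Q\psi|+|\p_t^{\le1}\p^{\le k-1}\psi|+(t^{-\delta}+1_{r\ge R})|\p^{\le k}\psi|.
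\]
Pair the equation with $t^{-3}\varphi$ and integrate. The terms on $\{t=t_2\}$ and $\{r=r_0\}$, and the term from the weight, have favourable signs. Since $\Delta'>0$ for all $r\ge r_0$, we find that $\p_r^k\psi_-$ is small.

By interpolation, every derivative of $\psi_-$ of order $k$ that contains a $\p_r$ is small. The first row of $Q$ gives $\p_r^k\psi_+=-\p_r^{k-1}\eth\psi_-$ up to small terms. This is small because $k\ge2$. Hence every derivative of $\psi_+$ of order $k$ that contains a $\p_r$ is small. Since $\eth$ and $\eth'$ are elliptic, the first row now shows that $\Omega^k\psi_-$ is small, and then the second row shows that $\Omega^k\psi_+$ is small.

This proves \eqref{red}. The same argument with $Q=H'$ and no time variable proves \eqref{red0}.
\end{proof}

Define the \emph{growth exponent} of $w$ by
\[
\ee(w)=\inf\Big\{\nu:\int_{t_0}^\infty t^{-2\nu-1}\|w(t)\|^2dt<\infty\Big\}.
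\]

\begin{prop}\label{prop:bdd}
If $u=\cG f$, then $\ee(\bD^ku)\le1$ for all $k$.
\end{prop}

\begin{proof}
Let $k\ge2$. Let $X_{\rm n}$ and $X_{\rm f}$ be the norms $\nn{\bD^{\le k}u}_1$ over $\{r\le\tau\}$ and $\{r\ge\tau\}$. They are finite by Lemma \ref{lem:comm}. By \eqref{red}, \eqref{charge2} and \eqref{commT},
\[
X_{\rm n}\lesssim C_1+\nn{T^{\le k}u}_1\lesssim C_1+t_1^{-\delta}(X_{\rm n}+X_{\rm f}).
\]
By \eqref{KS}, \eqref{charge2} and \eqref{commG},
\[
X_{\rm f}\lesssim C_1+\sum_{j\le k}\nn{\Gamma^{\le j}u}_{1+j}\lesssim C_1+\sum_{j\le k}\nn{\tau^{1-j}(\lambda+\tau^{-\delta})D\Gamma^{\le j-1}u}_1\lesssim C_1+X_{\rm n}+t_1^{-\delta}X_{\rm f}.
\]
The last step uses $\tau^{1-j}|D\Gamma^{\le j-1}u|\lesssim|\bD^{\le j}u|$, and $\lambda\le2/\tau$ for $r\ge\tau$. For large $t_1$ the two inequalities bound $X_{\rm n}+X_{\rm f}$ independently of $t_2$.
\end{proof}

\section{Integrated local energy estimates on Kerr--Newman}\label{sec:iled}

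\subsection{Zero frequency}
Let $\|w\|_{k,b}$ be the norm of $r^b\{r\p_r,\Omega_i\}^{\le k}w$ in $L^2(r^{-1}dr\,d\omega)$ on $\{r\ge r_0\}$. In this section, compactly supported functions need not vanish at $r=r_0$.

\begin{lemma}\label{lem:zero}
For $0<b<1$, $k\ge1$ and smooth compactly supported $w$,
\[
\|w\|_{k,b}\lesssim\|Hw\|_{k-1,b+1}+\|Hw\|_{H^{k+1}(r\le R+2)}.
\]
\end{lemma}

\begin{proof}
When $M=a=e=0$, the operator $rH$ acts on multiples of $r^zY^\pm_{\ell m}$ by the matrix $\left(\begin{smallmatrix}-z-1&\ell\\-\ell&z+1\end{smallmatrix}\right)$. Its singular values $|z+1\pm\ell|$ are comparable to $|z|+\ell$ on $\operatorname{Re}z=-b$. The true operator differs by terms of relative size $O(1/r)$. So the Mellin transform gives the estimate for $w$ supported at large $r$.

Combining this with ellipticity and \eqref{red0}, we bound $\|w\|_{k,b}$ by the right side plus the $L^2$ norm of $w$ on a compact set. By Rellich's theorem and the usual contradiction argument, the last term can be dropped if $Hw=0$ and $\|w\|_{1,b}<\infty$ imply $w=0$.

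Take such a $w$, and let $\psi_\pm(r)$ be one harmonic of $(rw_+,w_-)$. Then
\begin{equation}\label{static}
\psi_+'=\ell\psi_-,\qquad \Delta\psi_+''+(r-M+2iam)\psi_+'=\ell^2\psi_+ .
\end{equation}
The operator on the left of the second equation sends $r^j$ to $j^2r^j$ plus lower powers. Hence there is a polynomial solution of degree $\ell$. The Frobenius exponents at $r_+$ are $0$ and $\frac12-2iam/\Delta'(r_+)$, and the second gives $|\psi_-|\sim|r-r_+|^{-1/2}\notin L^2$. So on each side of $r_+$, the function $\psi_+$ is a multiple of the polynomial, which does not vanish at $r_+$. For $r>r_+$ the multiple is zero because $b>0$. For $r<r_+$ it is zero by continuity.
\end{proof}

For $\ell=1$ the polynomial solution of \eqref{static} is $(\psi_+,\psi_-)=(r-M+2iam,1)$. This is the origin of $R_{1m}$ in \eqref{profile}.

\subsection{All frequencies}

\begin{prop}\label{prop:iled}
There is $N\ge1$ such that, for all $B\ge2$ and all smooth compactly supported $w$ on $\mathbb R_\tau\times\{r\ge r_0\}$,
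\[
\|r^{-1}w\|_{L^2}^2\lesssim B^{-1}\|w\|^2_{H^2}+B^N\|\cL w\|_{H^2}^2 .
\]
\end{prop}

\begin{proof}
\emph{Step 1: separation.} Take the Fourier transform, $\p_\tau\to-i\xi$. The frequencies $|\xi|\ge B$ are controlled by the first term on the right. The frequencies $|\xi|\le1/B$ are controlled by Lemma \ref{lem:zero} with $k=1$ and $b=\frac12$. Fix $\xi$ with $1/B\le|\xi|\le B$.

The operator $\eth+a\xi\sin\theta=e^{a\xi\cos\theta}\eth\,e^{-a\xi\cos\theta}$, from spin weight $-\frac12$ to $\frac12$, is elliptic and invertible and commutes with $\p_\phi$. Expand $w$ in its orthonormal singular vectors, with singular values $\Lambda>0$ and $\p_\phi=im$. The modes with $\Lambda>B^2$ or $|m|>B^2$ contribute $O(B^{-2})\|w\|_{H^1}^2$. On any one mode, so does the region $r\ge B$, and an $r$-interval of length $2/B$ contributes $O(B^{-1})\|w\|^2_{H^1}$.

Consider a mode with $\Lambda,|m|\le B^2$, and put
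\[
\cF=\int_{r_0}^\infty|w||\cL w|\,r^3|\Delta|^{-1/2}dr\lesssim\|w\|_{H^1}\|\cL w\|_{H^1},
\]
where only radial derivatives are needed. We shall find $r_c\ge r_+$ such that
\begin{equation}\label{goal}
\int_I|w|^2dr\lesssim B^C\cF,\qquad I=\{r_0\le r\le B,\ |r-r_+|\ge1/B,\ |r-r_c|\ge1/B\},
\end{equation}
with an absolute constant $C$. Summing over the modes, integrating in $\xi$ and using the Cauchy--Schwarz inequality then proves the proposition.

\emph{Step 2: the radial system.} Let $\psi$ be $(rw_+,w_-)$ multiplied by the phase $e^{i\xi(v_*-\tau)}$, and let $K=(r^2+a^2)\xi-am$. Then
\[
-\p_r\psi_++\Lambda\psi_-=f_+,\qquad(\Delta\p_r+r-M-2iK)\psi_--\Lambda\psi_+=f_-,
\]
with $|f_+|\le r|\cL w|$ and $|f_-|\le r^2|\cL w|$. By complex conjugation we may assume $\xi>0$. Since
\[
\p_r(|\psi_+|^2-\Delta|\psi_-|^2)=-2\operatorname{Re}(\bar\psi_+f_++\bar\psi_-f_-),
\]
we have $|\psi_+|^2-\Delta|\psi_-|^2=O(\cF)$ everywhere. This proves \eqref{goal} on $r<r_+$, and shows that $|\psi_+(r_+)|^2\lesssim\cF$.

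For $r>r_+$ put $z=\int_{r_+}^r\Delta^{-1/2}dr$, and let a prime denote $d/dz$. Define
\[
V=K\Delta^{-1/2},\qquad\varrho=|\psi_+|^2+\Delta|\psi_-|^2,\qquad p+iq=2\Delta^{1/2}\psi_+\bar\psi_- ,
\]
so that $|p+iq|\le\varrho$. Write $\doteq$ for equality up to a function of norm $O(\cF)$ in $L^1(dz)$. Then
\[
\varrho'\doteq2\Lambda p,\qquad p'\doteq2\Lambda\varrho+2Vq,\qquad q'\doteq-2Vp .
\]
The function $E=(V\varrho+\Lambda q)/(|V|+2B^2)$ satisfies $|E|\le\varrho$, so it is $O(\cF)$ at both ends. Moreover
\begin{equation}\label{E}
E'\doteq V'\Theta,\qquad\Theta=\frac{2B^2\varrho-\operatorname{sgn}(V)\Lambda q}{(|V|+2B^2)^2}\ge\frac{B^2\varrho}{(|V|+2B^2)^2}.
\end{equation}
A computation gives
\[
\p_rV=(r-M)\Delta^{-3/2}\big(\xi\kappa(r)-K(r_+)\big),\qquad\kappa=\frac{2r\Delta}{r-M}-r^2+r_+^2 .
\]
Here $\kappa(r_+)=0$ and $\p_r\kappa=\frac{2\Delta}{r-M}+2r\big(1-\frac{\Delta}{(r-M)^2}\big)\gtrsim1$. Let $r_c$ be the zero of $\p_rV$ if $K(r_+)>0$, and let $r_c=r_+$ otherwise. Put $z_c=z(r_c)$. On $I\cap\{r>r_+\}$ we then have
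\begin{equation}\label{lower}
|\p_rV|\gtrsim B^{-C},\qquad|z-z_c|\gtrsim B^{-C},\qquad\min(\varrho,\Theta)\gtrsim B^{-C}|w|^2 .
\end{equation}
If $K(r_+)\le0$, then $V'\ge0$, and integrating \eqref{E} proves \eqref{goal}.

\emph{Step 3: the case $K(r_+)>0$.} Now $V$ is positive, tends to $+\infty$ at both ends, and has its only critical point at $z_c$. Integrating \eqref{E} from the two ends gives
\begin{equation}\label{E2}
E(z)=-\int_0^z|V'|\Theta+O(\cF)\quad(z\le z_c),\qquad E(z)=-\int_z^\infty|V'|\Theta+O(\cF)\quad(z\ge z_c).
\end{equation}
In particular $E\le C\cF$. Where $V\ge2B^2$ we have $E\ge\varrho/4$, hence $\varrho\lesssim\cF$, and \eqref{goal} holds on that set.

It remains to treat the interval $J=\{V<2B^2\}$. There $r\lesssim B^3$, so its $z$-length is $O(\log B)$. At its endpoints $|p|\le\varrho\lesssim\cF$. Since $(V+\Lambda)(\varrho+q)\ge0$,
\[
p'\doteq2(\Lambda\varrho+Vq)\ge-2(V+2B^2)E .
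\]
Integrating over $J$ and using $E\le C\cF$, we get $\int_J|E|\,dz\lesssim\cF\log B$. Inserting \eqref{E2} and changing the order of integration gives
\[
\int_J|z-z_c|\,|V'|\,\Theta\,dz\lesssim\cF\log B .
\]
By \eqref{lower}, this completes the proof of \eqref{goal}.
\end{proof}

\section{Weighted estimates}\label{sec:vf}

\begin{prop}\label{prop:con}
There is $N_0$ such that $\cG f\in\cX^{-N_0}$ for every source $f$.
\end{prop}

The point is that the power of $\tau$ does not depend on the number of derivatives. We first treat the fields $Z$ and then the derivatives transversal to $\Scri$. Throughout, $u=\cG f$.

\subsection{Scaling and rotations}
By Proposition \ref{prop:bdd}, $\ee(\bD^jZ^ku)\le k+1$ for all $j$. We use the following consequence of the inequality $\|w\|_{H^j}\lesssim\|w\|_{L^2}^{1-j/J}\|w\|_{H^J}^{j/J}$ on unit balls, with $J\to\infty$.

\smallskip
\noindent$(*)$ \emph{Suppose that the exponents $\ee(\bD^jw)$ over a region $\{r\le c\tau\}$ or $\{r\le c\}$ are bounded uniformly in $j$. Then, after $c$ is decreased slightly, they are all at most the exponent of $w$ over the original region.}
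\smallskip

Let $d_k=\ee(\tau D\Gamma^{\le k-1}u)$, which is less than $+\infty$. We claim that $d_k\le0$ for all $k\ge1$. Suppose not, let $k$ be the first index with $d:=d_k>0$, and note that \eqref{commG} gives
\begin{equation}\label{ind}
\ee(\Gamma^{\le k}u)\le d,\qquad\ee(\tau\cP\Gamma^{\le k}u)\le d,\qquad\ee(\tau\cP\Gamma^{\le k-1}u)\le0 .
\end{equation}

\emph{Step 1: a gain for small $r$.} Let $w=\Gamma^ju$ with $j\le k$. For large $\tau_*$, let $w_*$ be $\mathring w$ cut off smoothly to $\{\tau\sim\tau_*,\ r\lesssim\tau_*^{1/2}\}$. By \eqref{ind}, $(*)$ and Lemma \ref{lem:structure}, for every $\varepsilon>0$,
\[
\|w_*\|_{H^2}\lesssim\tau_*^{1/2+d+\varepsilon},\qquad\|\cL w_*\|_{H^2}\lesssim\tau_*^{1/2+d-\delta+\varepsilon}.
\]
Apply Proposition \ref{prop:iled} with $B=\tau_*^{\delta/N}$. Since $\lambda\lesssim\tau^{-1/2}$ for $r\gtrsim\tau^{1/2}$, we obtain $\ee(\lambda w)\le d-\delta/(2N)$. By H\"older's inequality,
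\begin{equation}\label{gain}
\ee(\lambda^{1/4}\Gamma^{\le k}u)\le d-\eta,\qquad\eta=\delta/(8N).
\end{equation}

\emph{Step 2: recovering all derivatives.} We show that for $\alpha\in\{0,\frac14\}$,
\begin{equation}\label{rec}
\ee(\tau\lambda^\alpha D\Gamma^{\le k-1}u)\le\max\{0,\ d-\delta,\ \ee(\lambda^\alpha\Gamma^{\le k}u)\}.
\end{equation}
Let $w=\Gamma^ju$ with $j\le k-1$, and put
\[
W=|\cP w|+\tau^{-\delta}|Dw|+\tau^{-1}|\Gamma^{\le1}w|.
\]
By \eqref{ind}, $\ee(\tau\lambda^\alpha W)$ is at most the right side of \eqref{rec}. For $r\ge\tau$, \eqref{KS} gives $|Dw|\lesssim W$. We also have $|\p_\tau w|\lesssim W$ everywhere: use \eqref{KS} for $r\ge R$, and $\tau\p_\tau=S+x\p_x$ for $r\le R$. Hence $|H(\zeta(r/\tau)\mathring w)|\lesssim W$. Now apply Lemma \ref{lem:zero} at each $\tau$, with one derivative and $b=\frac12-\alpha$. The local $H^2$ term is handled by $(*)$. This proves \eqref{rec}.

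\emph{Step 3: conclusion.} By \eqref{gain} and \eqref{rec} with $\alpha=\frac14$, we have $\ee(\tau\lambda D\Gamma^{\le k-1}u)\le\max\{0,d-\eta\}$. Then \eqref{commG} and \eqref{charge2} give $\ee(\Gamma^{\le k}u)\le\max\{0,d-\eta\}$. Now \eqref{rec} with $\alpha=0$ gives $d\le\max\{0,d-\eta\}$, a contradiction. This proves the claim.

Thus $\ee(\Gamma^ku)\le0$ for all $k$. By \eqref{KS} for $r\ge R$ and $(*)$ for $r\le R$, also $\ee(Z^ku)\le0$. Sobolev embedding in $(\log\tau,\log x)$ and on the sphere yields $u=O_Z(\tau s^{-1/2})$. That is,
\begin{equation}\label{start}
u\in\cA^{-1}_{-1/2}.
\end{equation}

\subsection{Regularity at null infinity}
By \eqref{start}, only the region $y:=x\tau\le1$ remains. There, by Lemma \ref{lem:structure}, the equation reads
\begin{align}
\lambda\p_xu_-&=\cA^0_\gamma Z^{\le1}u+\cA^0_\gamma\,\tau f_-,\label{tr1}\\
(\mathcal T+c)u_+&=\cA^0_\gamma Z^{\le1}u_-+\cA^0_\gamma\,\tau f_+,\label{tr2}
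\end{align}
where $c\in\cA^0_\gamma$, and $\mathcal T=\tau\p_\tau+\frac y2x\p_x+\cA^\delta_\gamma\cdot(x\p_x,\Omega_i)$ has real coefficients and is parallel to $\Lb$.

Along an integral curve of $\mathcal T$ we have $d\log y/d\log\tau\ge\frac12$. So the backward curves stay in $\{y\le1\}$ until they reach $\{t=t_0\}$. Along them, $\int(y+\tau^{-\delta})\,d\log\tau$ is bounded and $x$ changes by a bounded factor. Fix $N_0>1+\sup|c|$.

Suppose that $u\in\cA^{-N_0}_\beta$ for some non-integer $\beta\in[-\frac12,\gamma]$. Integrating \eqref{tr1} from $y=1$ gives $u_-\in\cA^{-N_0}_{\beta+1}$. So the right side of \eqref{tr2} lies in $\cA^{-N_0}_{\beta'}$, where $\beta'=\min\{\gamma,\beta+1\}>0$. We claim that $u_+\in\cA^{-N_0}_{\beta'}$, that is,
\begin{equation}\label{tr3}
|Z^k\p_x^ju_+|\lesssim\tau^{N_0+j}+\tau^{N_0+\beta'}x^{\beta'-j}.
\end{equation}

Use induction on $j$ and, for fixed $j$, on $k$. Apply $Z^k\p_x^j$ to \eqref{tr2}. The commutator terms of the form $Z^k\p_x^ju_+$ have coefficients $O(y+\tau^{-\delta})$. Every other term has fewer $\p_x$, or the same number of $\p_x$ and fewer $Z$. These terms obey the bound \eqref{tr3} by the induction hypothesis and the Leibniz rule; here we use that the coefficient of $\tau^{-1}\p_x$ in $\mathcal T$ lies in $\cA^0_{\gamma+1}$. Gr\"onwall's inequality along the curves now gives \eqref{tr3}.

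Starting from \eqref{start}, finitely many steps give $u\in\cA^{-N_0}_\gamma$. One more use of \eqref{tr1} gives $u_-\in\cA^{-N_0}_{\gamma+1}$. This proves Proposition \ref{prop:con}.\qed

\section{The asymptotic profiles}\label{sec:asymp}

Let $\cU_n$ be the span of the fields $u^n_{\ell m}$. For $\fu\in\cU_n$, let $\fu^\flat$ be obtained by replacing $R_{1m}$ with $r$. Then $\fu-\fu^\flat\in\lambda\cX^{n+3}$. The field $\fu^\flat$ is homogeneous of degree $-n-3$ in $(\tau,r)$. It satisfies $\cP_\flat\fu^\flat=0$, as one checks by substitution for $n=\ell-1$ and then by differentiating in $\tau$.

We also have
\begin{equation}\label{approx}
\cP\fu\in\cY^{n+3+\delta}.
\end{equation}
For $r\ge\tau^{1/2}$ this follows from Lemma \ref{lem:structure}. For $r\le\tau$ we have $\mathring\fu=\tau^{-n-3}w_0+O_Z(r\tau^{-n-4})$, where $w_0=O_Z(1)$ is stationary and $Hw_0=0$ by \eqref{static}. So $\cL\mathring\fu=O_Z(\tau^{-n-4})$, which gives \eqref{approx} for $r\le\tau^{1/2}$.

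\subsection{The flat equation}
In the next lemma the function spaces are defined by the same bounds on the Minkowski region $\{\tau>0,\ r>0\}$.

\begin{lemma}\label{lem:flat}
Let $0<\eta<\frac12$, and let $\nu=p+\eta<\gamma+2$ be a non-integer. Let $u$ be smooth and vanish for small $\tau$ and for small $r$. If $\cP_\flat u\in\lambda^\eta\cY^p$, then there are $\fu_n\in\cU_n$ such that
\[
u-\sum_{0\le n<\nu-3}\fu_n^\flat\in\lambda^\eta\cX^p .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: reduction to a source that is smooth at $\Scri$.} In $y=x\tau\le1$, subtract from $P_\flat\Psi$ its Taylor polynomial in $x$ of degree $\lfloor\gamma\rfloor$. The remainder $f$ satisfies
\begin{equation}\label{rem}
f_+=O_Z(\tau^{1-\nu}y^\beta),\qquad f_-=O_Z(\tau^{2-\nu}y^\beta)
\end{equation}
with $\beta=\gamma$. Given such an $f$ with $\beta\ge\gamma$, put
\[
\Psi_+'=\frac12\int_0^\tau f_+\,d\tau'=O_Z(\tau^{2-\nu}y^\beta),\qquad\Psi_-'=-\int_0^x(f_-+\eth'\Psi'_+)\,dx'=O_Z(\tau^{1-\nu}y^{\beta+1}).
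\]
The first bound uses $2-\nu+\beta>0$. The error $P_\flat\Psi'-f=((x^2\p_x+x)\Psi'_+-\eth\Psi'_-,\,0)$ satisfies \eqref{rem} with $\beta+1$.

Iterate, and sum the corrections with cutoffs $\zeta(y/\varepsilon_j)$ as in Borel's lemma. The sum lies in $\cX^\nu$ and is supported in $y\le1$, so it lies in $\lambda^\eta\cX^p$. After subtracting it, we may assume that $\cP_\flat u\in\lambda^{1+\eta}\cA^p_{\gamma'}$ for every $\gamma'$.

\emph{Step 2: inversion.} With $\omega\in S^2$, put
\[
z^0=-\tfrac12(\tau^{-1}+v^{-1}),\qquad\vec z=\tfrac12(\tau^{-1}-v^{-1})\,\omega,\qquad\check u=(\tau v^2\mathring u_+,\tau^2v\mathring u_-).
\]
Our region becomes the cone $|\vec z|<-z^0$, and $\Scri$ becomes its boundary. We have $|z^0|\sim\tau^{-1}$, $|z^0|/|\vec z|=\tau\lambda$ and $\check u=\tau^3\diag((2-s)^2,2-s)u$.

In the null coordinates $(\tau,v)$ the flat equation is $2\p_\tau(r\mathring u_+)=\eth\mathring u_-$, $2\p_v(r\mathring u_-)=\eth'\mathring u_+$. It keeps this form for $\check u$, with $(\tau,v,r)$ replaced by $(-1/\tau,-1/v,|\vec z|)$. So in Cartesian spinor components, with $\vec\sigma$ the Pauli matrices,
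\[
(\p_0+\vec\sigma\cdot\vec\p)\check u=\check f,\qquad|\p_0^l\vec\p^{\,k}\check f|\lesssim|z^0|^{\nu-3+\eta-l}\,|\vec z|^{-1-\eta-k}.
\]
It suffices to show that, up to a polynomial solution of degree less than $\nu-3$, $\check u$ obeys these bounds with $|\vec z|^{-\eta-k}$ in place of $|\vec z|^{-1-\eta-k}$.

Indeed, the homogeneous polynomial solutions of degree $n$ are exactly the images of the fields $\fu^\flat$ with $\fu\in\cU_n$. For $n=\ell-1$ the image of $(u^n_{\ell m})^\flat$ is $|\vec z|^{\ell-1}(Y^+_{\ell m},Y^-_{\ell m})$. This is a static, homogeneous, locally bounded solution, hence a polynomial. Time translation becomes a special conformal generator, which raises the degree of a polynomial solution by one. This produces $\sum_{\ell\le n+1}2\ell=(n+1)(n+2)$ independent solutions of degree $n$, which is the dimension of the space of their data on $\{z^0=0\}$.

\emph{Step 3: dyadic decomposition.} Write $\check f(z)=\sum_{j\ge j_0}2^{-j(\nu-4)}f_j(2^jz)$, with $f_j$ supported in $-2\le z^0\le-\frac12$. Extend the $f_j$ smoothly across the cone, with uniform bounds and with support in $|\vec z|\le3$. Let $w_j$ be the forward solution with source $f_j$. By finite speed of propagation,
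\[
\check u(z)=\sum_j2^{-j(\nu-3)}w_j(2^jz)\qquad\text{in the cone}.
\]

The following bounds are uniform in $j$ for $z^0\le1$. Since $\eta<\frac12$, each $\p_0^lf_j$ is bounded in $L^2(\mathbb R^3)$. By the energy estimate and the equation, $\p_0^lw_j$ is bounded in $H^1\subset L^6$. The inverse of $\vec\sigma\cdot\vec\p$ has a kernel of size $|\vec z|^{-2}$, so $|\p_0^lw_j|\lesssim|\vec z|^{-\eta}$. Elliptic estimates on balls of radius $|\vec z|/2$ give $|\p_0^l\vec\p^{\,k}w_j|\lesssim|\vec z|^{-\eta-k}$. For $z^0\ge-\frac14$ the equation is homogeneous, so there all derivatives of $w_j$ are bounded.

Let $d$ be the least nonnegative integer greater than $\nu-3$. Let $\pi_j$ be the Taylor polynomial of $w_j$ at $0$ of degree $d-1$, with $\pi_j=0$ if $d=0$. Each $\pi_j$ is a solution, and $\pi=\sum_j2^{-j(\nu-3)}\pi_j(2^jz)$ converges.

Fix $z$ with $|z^0|\sim2^{-J}$, and consider the $j$-th term of $\check u-\pi$. For $j<J-3$ it is $O(2^{-j(\nu-3)}2^{(j-J)d})$ by Taylor's theorem. For $j>J+3$ we have $w_j(2^jz)=0$, so the term is $O(2^{-j(\nu-3)}2^{(j-J)(d-1)})$, or zero if $d=0$. Both ranges sum to $O(2^{-J(\nu-3)})$. The remaining terms are $O(2^{-J(\nu-3)}(|z^0|/|\vec z|)^\eta)$. Derivatives are estimated in the same way.
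\end{proof}

\subsection{Improving the decay}

\begin{lemma}\label{lem:improve}
Let $0<\eta\le\delta$, and let $p+\eta<\gamma+2$ be a non-integer. Suppose that $u=\cG f\in\cX^p$ and $f\in\cY^{p+\eta}$. Then $u-\fu\in\cX^{p+\eta/2}$ for some $n$ and some $\fu\in\cU_n$, possibly zero.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:structure} and $\lambda+\tau^{-\eta}\lesssim\lambda^\eta$, Lemma \ref{lem:flat} applies to $(1-\zeta(r/R))u$. Since $u\in\cX^p$, homogeneity forces $\fu_n=0$ for $n+3<p$. So at most one term $\fu=\fu_n$ remains, and it has $n+3\ge p$. By \eqref{approx}, the difference $w=u-\fu$ satisfies
\[
w\in\lambda^\eta\cX^p,\qquad\cP w\in\cY^{p+\eta}.
\]
This proves the claim in $\{r\ge\tau\}$.

In $\{r\le2\tau\}$, both $\p_\tau w$ and $\tau^{-1}w$ are $O_Z(\tau^{-p-1}r^{-\eta})$. Therefore
\[
H\big(\zeta(r/\tau)\mathring w\big)=O_Z(\tau^{-p-\eta}r^{-1}).
\]
Apply $(\tau\p_\tau)^j$, which commutes with $H$, and then Lemma \ref{lem:zero} with $b=\eta/2$ and all $k$. Sobolev embedding gives $\zeta(r/\tau)\mathring w=O_Z(\tau^{-p-\eta/2})$.
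\end{proof}

\begin{prop}\label{prop:dich}
Let $2\le q\le\gamma+2$, let $f\in\cY^q$ be a source, and let $u=\cG f$. Then either $u\in\cX^p$ for all $p<q$, or $u-\fu\in\cX^{n+3+\epsilon}$ for some $n<q-3$, some nonzero $\fu\in\cU_n$ and some $\epsilon>0$.
\end{prop}

\begin{proof}
By Proposition \ref{prop:con}, $p_*=\sup\{p:u\in\cX^p\}>-\infty$. Suppose that $p_*<q$. Choose $\eta\in(0,\delta]$ with $p_*+\eta<q$, and $p\in(p_*-\eta/2,p_*)$ with $p+\eta\notin\mathbb Z$. Lemma \ref{lem:improve} gives $u-\fu\in\cX^{p+\eta/2}$, where $p+\eta/2>p_*$. Hence $\fu\ne0$. A nonzero $\fu\in\cU_n$ lies in $\cX^{p'}$ exactly for $p'\le n+3$, so $n+3=p_*$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:pfmain}
Multiply a regular solution by a function of $t$ that rises from $0$ to $1$ inside the slab. The product is $\cG f$, where $f$ has bounded support in $\tau$ and lies in every $\cY^q$. Proposition \ref{prop:dich} with $q=\gamma+2$ gives the alternative (a) or (b).

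An element of $\cX^p$ has
\begin{equation}\label{scribounds}
\alpha_j=O_Z(\tau^{j+2-p}),\qquad\beta_0=O_Z(\tau^{1-p}).
\end{equation}
So the remainder in \eqref{expansion} does not contribute to $\lim\alpha_{n+1}$. Neither does $\fu-\fu^\flat$. For $(u^n_{\ell m})^\flat$ we have
\[
\Psi_+=\p_\tau^{n+1-\ell}\big(\tau^{-\ell}(2+x\tau)^{-\ell-1}\big)Y^+_{\ell m},
\]
and the binomial series gives \eqref{limit}.

It remains to realize a given $\fu\in\cU_n$. Fix $q$ with $n+3<q<\min\{n+3+\delta,\gamma+2\}$. Let $\cY_0$ be the Fr\'echet space of sources in $\cY^q$. For $k\le n$ put $\cY_k=\{f\in\cY_0:\cG f\in\cX^{k+3}\}$; for $k=0$ this is consistent, by Proposition \ref{prop:dich}. Let $c_k:\cY_k\to\cU_k$ assign to $f$ the tail of order $\tau^{-k-3}$. Thus $\cY_{k+1}=\ker c_k$ for $k<n$, and
\[
c_k(f)^\flat(\tau,r,\cdot)=\lim_{j\to\infty}j^{k+3}(\cG f)(j\tau,jr,\cdot).
\]
Point values of $\cG f$ depend continuously on $f$. By the Banach--Steinhaus theorem and induction on $k$, each $\cY_k$ is closed and each $c_k$ is continuous. Extend the $c_k$ continuously to $\cY_0$ by the Hahn--Banach theorem, and put $c=(c_0,\dots,c_n)$.

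By \eqref{approx}, $f=\cP\big((1-\zeta(t-t_0))\fu\big)$ lies in $\cY^{n+3+\delta}$, and $c(f)=(0,\dots,0,\fu)$. Moreover $\zeta(\tau/j)f\to f$ in $\cY_0$. The image under $c$ of the sources with bounded support in $\tau$ is a subspace of a finite-dimensional space, hence closed. So some such source $f'$ has $c(f')=(0,\dots,0,\fu)$. For large $t$, the field $\cG f'$ is a regular solution with tail $\fu$.\qed

\section{Price's law}\label{sec:price}

\subsection{Newman--Penrose constants}\label{sec:NP}
For a metric of the form \eqref{bondi} we use, in $\{x\tau\le1\}$, the phase $\vartheta=0$ and the tetrad
\[
L=-\p_x,\qquad\Lb=2\p_\tau+2U^A\p_A+x^2F\p_x,\qquad h^{-1}=\mm\bar\mm .
\]
Here $\mm$ is tangent to the spheres and equals $\mathring\mm=\p_\theta+i\csc\theta\,\p_\phi$ at $x=0$. Since $\det h$ is fixed, we can choose its phase so that $\p_x\mm$ is a multiple of $\bar\mm$. Where $x\tau\le2$, the Kerr--Newman tetrad and phase differ from the flat ones by terms in $\cA^1_{\gamma+1}$. So this choice extends to an adapted tetrad, by interpolating Lorentz transformations close to the identity.

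Define $k$ and $\varpi$ by $\p_xU=\bar k\mm+k\bar\mm$ and $[\mm,\Lb]=\varpi\mm$ modulo $\bar\mm$ and $L$. With divergences taken for $d\tau\,dx\,d\omega$, we claim that
\begin{equation}\label{Pbondi}
P=\begin{pmatrix}\Lb+\frac12\dv\Lb+\frac i2\operatorname{Im}\varpi&-\cD\\ \cD^*&-\p_x\end{pmatrix},\qquad\cD=\mm+\tfrac12\dv\mm+\tfrac12k .
\end{equation}
In this paragraph only, the Greek letters below denote the spin coefficients of \cite{NP62}. By \cite{Te}, the diagonal entries of $P$ are $\Lb+\mu-\gamma$ and $L+\epsilon-\rho$, and the upper right entry is $-(\mm+\beta-\tau)$. The commutation relations of \cite{NP62} give, for our tetrad,
\[
\bar\pi=\tau=\bar\alpha+\beta=-k,\qquad\beta-\bar\alpha=\dv\mm,\qquad\operatorname{Im}\rho=\operatorname{Im}\mu=\operatorname{Im}\epsilon=0,\qquad\operatorname{Im}\varpi=-2\operatorname{Im}\gamma .
\]
These determine $\cD$ and the imaginary parts on the diagonal. Skew-adjointness determines the rest, which proves \eqref{Pbondi}.

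Assume now \eqref{bondi2}, and write $\mm=\mathring\mm+x\sigma\bar{\mathring\mm}+O(x^2)$, where $\sigma$ has spin weight $2$. On spin weight $-\frac12$,
\[
\mm+\tfrac12\dv\mm=\eth+x\big(\sigma\eth'+\tfrac12(\eth'\sigma)\big)+O(x^2).
\]
We have $C^{AB}=-\sigma\bar{\mathring\mm}^A\bar{\mathring\mm}^B+\text{c.c.}$, so $\mathring\nabla_BC^{AB}=-(\eth'\sigma)\bar{\mathring\mm}^A+\text{c.c.}$ By \eqref{bondi2}, $k=x\,\eth'\sigma+o(x)$. Therefore
\[
\cD=\eth+x\cD_1+o(x),\qquad\cD_1\beta=\eth'(\sigma\beta).
\]
Also $\varpi=O(x^2)$, because $\p_\tau\mm=x(\p_\tau\sigma)\bar\mm+O(x^2)$.

Let $\beta_j$ be the Taylor coefficients of $\Psi_-$ in $x$. The lowest orders of $P\Psi=0$ are
\begin{equation}\label{rec1}
2\p_\tau\alpha_0=\eth\beta_0,\qquad\beta_1=-\eth'\alpha_0,\qquad2\p_\tau\alpha_1=-(\eth\eth'+1)\alpha_0+\eth'(\sigma\beta_0).
\end{equation}
The product $\sigma\beta_0$ has spin weight $\frac32$, so it has no $\ell=1$ mode. Since $\eth\eth'=-\ell^2$ on the $\ell$ mode, $\Pi_1\alpha_1$ is constant.

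If $\gamma>2$, let $\cD_2$ be the coefficient of $x^2$ in $\cD$. Let $\mathcal K$ be the coefficient of $x^2$ in $2U^A\p_A+\dv U+\frac i2\operatorname{Im}\varpi$. The next order of $P\Psi=0$ is
\[
2\beta_2=-\eth'\alpha_1+\cD_1^*\alpha_0,\qquad2\p_\tau\alpha_2+2\alpha_1+(\mathcal K-3\fm)\alpha_0=\eth\beta_2+\cD_1\beta_1+\cD_2\beta_0 .
\]
Eliminating $\beta_1$ and $\beta_2$, we get
\begin{equation}\label{rec2}
2\p_\tau\alpha_2=-\tfrac12(\eth\eth'+4)\alpha_1+3\fm\alpha_0+\cB_1\alpha_0+\cB_2\beta_0,
\end{equation}
where
\begin{equation}\label{B12}
\cB_1=-\mathcal K+\tfrac12\eth\cD_1^*-\cD_1\eth',\qquad\cB_2=\cD_2 .
\end{equation}

\subsection{Proof of Theorem \ref{thm:price}}
Since $\gamma>1$, Theorem \ref{thm:main} gives \eqref{expansion} and \eqref{limit} with $n=0$, possibly with zero coefficients. The numerical factor in \eqref{limit} is $-\frac14$, and $\Pi_1\alpha_1$ is constant. This proves (i).

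If $\Pi_1\alpha_1=0$ and $\gamma>2$, the same statements hold with $n=1$. The factor in \eqref{limit} is then $\frac3{16}$ for both $\ell=1$ and $\ell=2$. Moreover $\Pi(\eth\eth'+4)\alpha_1=3\Pi_1\alpha_1=0$. Integrating \eqref{rec2} gives \eqref{coeff} and proves (ii).

For (iii) we use the following observation.

\smallskip
\noindent$(**)$ \emph{If $f$ is compactly supported in the interior of $\mathcal M$, then outside a compact set $\cG f$ agrees with a solution whose data are compactly supported.}
\smallskip

Indeed, subtract from $\cG f$ the backward solution with the same source. By the spacelike hypersurfaces used for \eqref{charge}, the past of the support of $f$ stays away from $\Scri$ and from $\{r=r_0\}$.

Take $G\in C_c^\infty((1,2))$ with $\int G=1$, and take $\tau_*$ large. The field
\[
\Psi^*=\big(G(\tau/\tau_*)Y^+_{1m},\ -(2\p_\tau+x)G(\tau/\tau_*)Y^-_{1m}\big)
\]
solves $P_\flat\Psi^*=0$. Let $u^*$ be its rescaling \eqref{rescale}, and put
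\[
\zeta_*=\zeta(4\tau_*x),\qquad f^*=\zeta_*(\cP-\cP_\flat)u^*,\qquad u=\zeta_*u^*-\cG f^* .
\]
Then $u=\cG([\cP,\zeta_*]u^*)$, so $(**)$ applies to $u$. By (i), $u$ has no $\tau^{-3}$ tail, and hence neither has $\cG f^*$.

By the hypothesis of (iii), $\cP-\cP_\flat\in\tau^{-1}\cV$ in $\{x\tau\le1\}$. Hence $\tau_*^{-1}f^*$ is bounded in $\cY^4$ as $\tau_*\to\infty$. As in Section \ref{sec:pfmain}, the sources in $\cY^4$ without a $\tau^{-3}$ tail form a closed subspace. By Proposition \ref{prop:dich}, $\cG$ maps this subspace into $\cX^{7/2}$, and by the closed graph theorem it does so continuously. By \eqref{scribounds}, the field $\cG f^*$ therefore has
\[
\alpha_0=O_Z(\tau_*\tau^{-3/2}),\qquad\beta_0=O_Z(\tau_*\tau^{-5/2}),
\]
and it vanishes for $\tau\le\tau_*/2$.

The hypothesis also shows that $\fm-M$ and the coefficients of $\cB_1$ are $O(\tau^{-\delta})$, and that the coefficients of $\cB_2$ are $O(\tau^{1-\delta})$. So \eqref{coeff}, applied to $u$, gives
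\[
\sum_{m'}c_{1m'}Y^+_{1m'}=8M\tau_*Y^+_{1m}+O(\tau_*^{1-\delta}+\tau_*^{1/2}).
\]
For large $\tau_*$, the choices $m=\pm\frac12$ give two independent vectors in $\mathbb C^2$. This proves (iii).\qed

\subsection{Proof of Theorem \ref{thm:dyn}}
Consider compactly supported data. In case (i) the metric is of Bondi type. By \eqref{rec1}, $2\p_\tau\Pi_2\alpha_1=3\Pi_2\alpha_0$. The function $\alpha_1$ vanishes initially and tends to zero, so $\int\Pi_2\alpha_0\,d\tau=0$. Then \eqref{coeff} becomes
\[
\sum_mc_{2m}Y^+_{2m}=8\int\chi\,\Pi_2\alpha_0\,d\tau .
\]
In case (ii), \eqref{Pbondi} gives $2\p_\tau\Pi_1\alpha_1=-\chi\Pi_1\alpha_0$. So by \eqref{limit} the $\tau^{-3}$ tail has
\[
\sum_mc_{1m}Y^+_{1m}=2\int\chi\,\Pi_1\alpha_0\,d\tau .
\]

In both cases $2\p_\tau\alpha_0=\eth\beta_0$. Hence the right sides are surjective linear functions of $\beta_0$, continuous for the $L^2$ norm on a bounded part of $\Scri$. Since the targets have finite dimension, it suffices to show that the functions $\beta_0$ coming from compactly supported data are dense in that space.

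Let $\beta$ be smooth and compactly supported in the interior of $\Scri$, and put $\Psi^\varepsilon=(0,\zeta(x/\varepsilon)\beta)$. Then
\[
P\Psi^\varepsilon=\big(-\zeta(x/\varepsilon)\eth\beta,\ -\varepsilon^{-1}\zeta'(x/\varepsilon)\beta\big).
\]
Let $\Psi'$ be the forward solution of $P\Psi'=(\zeta(x/\varepsilon)\eth\beta,0)$. This source is $O(\varepsilon^{1/2})$ in $L^2$, and the flux of the charge through $\Scri$ is $\int|\Psi'_-|^2d\tau\,d\omega$. So $\Psi'_-|_{x=0}$ is $O(\varepsilon^{1/2})$ in $L^2$ on bounded intervals. The field $\Psi^\varepsilon+\Psi'$ has a source compactly supported in the interior of $\mathcal M$, so $(**)$ applies to it. Its $\beta_0$ tends to $\beta$ as $\varepsilon\to0$.\qed

\begin{thebibliography}{99}

\bibitem{AAG} Y. Angelopoulos, S. Aretakis and D. Gajic, \emph{Late-time asymptotics for the wave equation on spherically symmetric, stationary spacetimes}, Adv. Math. \textbf{323} (2018), 529--621.

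\bibitem{Ch} S. Chandrasekhar, \emph{The solution of Dirac's equation in Kerr geometry}, Proc. Roy. Soc. London A \textbf{349} (1976), 571--575.

\bibitem{Chr} D. Christodoulou, \emph{Global solutions of nonlinear hyperbolic equations for small initial data}, Comm. Pure Appl. Math. \textbf{39} (1986), 267--282.

\bibitem{DR} M. Dafermos and I. Rodnianski, \emph{A proof of the uniform boundedness of solutions to the wave equation on slowly rotating Kerr backgrounds}, Invent. Math. \textbf{185} (2011), 467--559.

\bibitem{DRS} M. Dafermos, I. Rodnianski and Y. Shlapentokh-Rothman, \emph{Decay for solutions of the wave equation on Kerr exterior spacetimes III}, Ann. of Math. \textbf{183} (2016), 787--913.

\bibitem{GK} D. Gajic and L. Kehrberger, \emph{Linear and nonlinear late-time tails on dynamical black hole spacetimes via time integrals}, arXiv:2511.23242.

\bibitem{H1} P. Hintz, \emph{A sharp version of Price's law for wave decay on asymptotically flat spacetimes}, arXiv:2004.01664.

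\bibitem{H2} P. Hintz, \emph{(Non-)Linear waves on asymptotically flat spacetimes. II: trapping, bound states, nonlinear applications}, arXiv:2606.28008.

\bibitem{KS} S. Klainerman and T. Sideris, \emph{On almost global existence for nonrelativistic wave equations in 3D}, Comm. Pure Appl. Math. \textbf{49} (1996), 307--321.

\bibitem{LO} J. Luk and S.-J. Oh, \emph{Late time tail of waves on dynamic asymptotically flat spacetimes of odd space dimensions}, arXiv:2404.02220.

\bibitem{MZ} S. Ma and L. Zhang, \emph{Sharp decay estimates for massless Dirac fields on a Schwarzschild background}, J. Funct. Anal. \textbf{282} (2022); arXiv:2008.11429.

\bibitem{MZ2} S. Ma and L. Zhang, \emph{Sharp decay for Teukolsky equation in Kerr spacetimes}, arXiv:2111.04489.

\bibitem{MTT} J. Metcalfe, D. Tataru and M. Tohaneanu, \emph{Price's law on nonstationary space-times}, Adv. Math. \textbf{230} (2012), 995--1028.

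\bibitem{MTT2} J. Metcalfe, D. Tataru and M. Tohaneanu, \emph{Pointwise decay for the Maxwell field on black hole space-times}, Adv. Math. \textbf{316} (2017), 53--93.

\bibitem{Mi} P. Millet, \emph{Optimal decay for solutions of the Teukolsky equation on the Kerr metric for the full subextremal range $|a|<M$}, arXiv:2302.06946.

\bibitem{NP62} E. Newman and R. Penrose, \emph{An approach to gravitational radiation by a method of spin coefficients}, J. Math. Phys. \textbf{3} (1962), 566--578.

\bibitem{NP68} E. Newman and R. Penrose, \emph{New conservation laws for zero rest-mass fields in asymptotically flat space-time}, Proc. Roy. Soc. London A \textbf{305} (1968), 175--204.

\bibitem{Pa} D. Page, \emph{Dirac equation around a charged, rotating black hole}, Phys. Rev. D \textbf{14} (1976), 1509.

\bibitem{Pr} R. Price, \emph{Nonspherical perturbations of relativistic gravitational collapse. I, II}, Phys. Rev. D \textbf{5} (1972), 2419 and 2439.

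\bibitem{Sa} R. Sachs, \emph{Gravitational waves in general relativity VIII. Waves in asymptotically flat space-time}, Proc. Roy. Soc. London A \textbf{270} (1962), 103--126.

\bibitem{Te} S. Teukolsky, \emph{Perturbations of a rotating black hole. I}, Astrophys. J. \textbf{185} (1973), 635--648.

\bibitem{Tr} L. Tresoldi, \emph{Nonlinear stability of Schwarzschild black holes for the Einstein--massless Dirac system in spherical symmetry}, arXiv:2611.03708.

\end{thebibliography}
\end{document}
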